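# Hard and soft degree constraints: an optimal sandwich theorem for general degree sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be a degree sequence on $n$ vertices, and let $\lambda_0$ be the least eigenvalue of the Fisher information of the β-model fitted to $d$. We prove that if $\lambda_0\gg\log n$, then the uniformly random graph with degrees $d$ lies, with high probability, between two β-model graphs whose log-odds differ from the fitted ones by $O(\sqrt{\log n/\lambda_0})$. No sparsity or regularity is assumed. For regular graphs this gives a short proof of the Kim–Vu sandwich conjecture, with the optimal order of error. The theorem also covers power-law and dense irregular sequences, and extends to bipartite graphs, orientations and factors of weighted host graphs.

## 1. Introduction

There are two kinds of null model for a network with degree sequence $d$. The *hard* model $\mathcal G(d)$ is uniform on the simple graphs on $[n]$ with these degrees. It is the reference distribution for exact conditional tests. *Soft* models have independent edges. The canonical one is the β-model [3], fitted by maximum likelihood:
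$$\operatorname{logit}p_{uv}=\beta_u+\beta_v,\qquad \sum_{v\ne u}p_{uv}=d_u\quad(u\in[n]).\tag{1}$$
Conditioned on having degrees $d$, it becomes $\mathcal G(d)$.

Write $M=\sum_vd_v$. Perry and Wolfe [17] asked whether the choice of null model matters. They showed that a family of soft models has essentially the same fitted probabilities when $d_{\max}^2\ll M$. We compare the soft model with the hard one, in the strong sense of a coupling by inclusion.

### 1.1 Previous results

**Regular sequences.** Kim and Vu [12] conjectured that for $d\gg\log n$ the random $d$-regular graph can be sandwiched between two binomial random graphs of density $(1+o(1))d/n$. After progress in [5, 7, 13], Gao, Isaev and McKay [8] proved this for $d\gg\log^4n$. Behague, Il'kovič and Montgomery [2] then proved it in full. They asked how small the $o(1)$ can be. They also left open the extension to asymptotically equal degrees, conjectured in [7, Conjecture 1.4] and partly proved in [7, 8].

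**Heterogeneous sequences.** Here only the lower inclusion was known. Gao and Ohapkin [10] proved it, with asymptotically correct probabilities, when $d_{\min}\gg\log n$ and $d_{\max}^2=o(M)$. Under the weaker condition that the $d_{\max}$ largest degrees sum to $o(M)$, they lose a constant factor on pairs of hubs. They asked whether this loss can be removed, and whether other sequences can be treated. They raised the upper inclusion as well, but did not go so far as to conjecture it.

**Edge probabilities.** Asymptotic formulas are known for sparse sequences [9, 15], near-regular sequences [14] and dense tame sequences (see [1, 11]). Isaev and McKay [11] treat factors of dense host graphs with bounded $|\beta_u-\beta_v|$ and degrees $n^{\Omega(1)}$. For general sequences, Mehrdad [16] compares the hard and soft models in cut norm.

### 1.2 Results for the uniform model

Let $\mu_p$ be the law with independent edges and edge probabilities $p_e$. Given $\varepsilon>0$, define $p^\pm$ by
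$$\operatorname{logit}p_e^\pm=\operatorname{logit}p_e\pm\varepsilon .$$
Both $p_e^\pm/p_e$ and $(1-p_e^\pm)/(1-p_e)$ then lie in $[\mathrm e^{-\varepsilon},\mathrm e^{\varepsilon}]$.

Put $c_e=p_e(1-p_e)$ and $D_v=\sum_{e\ni v}c_e$. The Fisher information $Q$ of (1) has diagonal entries $D_v$ and off-diagonal entries $c_{uv}$. Let $\lambda_0$ be its least eigenvalue. We assume $n\ge4$ throughout.

**Theorem 1.** *For each $\alpha\ge1$ there is $C$ with the following property. Let $d$ be graphical, let $p$ solve (1), and suppose $\lambda_0\ge C\log n$. Put $\varepsilon=C\sqrt{\log n/\lambda_0}$. Then there is a coupling of $G^-\sim\mu_{p^-}$, $G\sim\mathcal G(d)$ and $G^+\sim\mu_{p^+}$ such that*
$$\mathbb P(G^-\subseteq G\subseteq G^+)\ge1-n^{-\alpha}.$$
*Moreover, for all $u\ne v$,*
$$|\operatorname{logit}\mathbb P(uv\in G)-\beta_u-\beta_v|\le C\log n/\lambda_0 .$$

Thus, for every increasing test statistic, the exact conditional $p$-value lies between the $p$-values under two nearly identical soft models, up to $n^{-\alpha}$.

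The hypothesis can often be read off from the degrees.

**Proposition 2.** *Let $s=\min_v d_v(n-1-d_v)/(n-1)$, and suppose $s>0$.*

*(a) If the $2d_{\max}+1$ largest degrees sum to at most $M/4$, then (1) has a solution and $\lambda_0\ge d_{\min}/32$.*

*(b) If $d_{\max}-d_{\min}\le s/2$, then (1) has a solution and $\lambda_0\ge s/6$.*

*(c) If (1) has a solution with all $p_{uv}\in[\eta,1-\eta]$ (the tame sequences of [1]), then $\lambda_0\ge\eta(1-\eta)(n-2)$.*

For large $n$, case (a) includes power laws $d_i\asymp d_{\min}(n/i)^{1/(a-1)}$ with fixed $a>2$ and $d_{\max}=o(n)$. Their edge probabilities can range from $o(1)$ to $1-o(1)$. In all three cases (with $\eta$ fixed), the order of $\varepsilon$ in Theorem 1 is best possible; see Section 6.

**Corollary 3.** *(i) In case (b), if $s\ge C\log n$, then $G(n,p_-)\subseteq\mathcal G(d)\subseteq G(n,p_+)$ with probability at least $1-n^{-\alpha}$ under some coupling, where $C=C(\alpha)$ and*
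$$\operatorname{logit}p_\pm=\operatorname{logit}\frac{M}{n(n-1)}\pm C\Big(\sqrt{\frac{\log n}{s}}+\frac{d_{\max}-d_{\min}}s\Big).$$

*(ii) Suppose $d_{\min}\gg\log n$ and the $d_{\max}$ largest degrees sum to $o(M)$. Then with high probability $\mathcal G(d)$ lies between two independent-edge graphs with probabilities $(1+o(1))\,d_ud_v/(M+d_ud_v)$.*

Part (i) gives the Kim–Vu conjecture with relative error $O(\sqrt{\log n/d})$ for $d\le n/2$. This answers the question of [2] up to a constant factor. It also proves the near-regular conjecture of [7] whenever $s\gg\log n$ and $d_{\max}-d_{\min}=o(s)$. That covers every sequence with degrees $(1+o(1))d$ and $\log n\ll d\le(1-\Omega(1))n$.

Part (ii) removes the loss in [10] and supplies the upper inclusion. When $d_{\max}^2=o(M)$, it shows that any of the fitted models of Perry and Wolfe can be used for the sandwich.

Bounds on the extreme degrees alone cannot replace the hypothesis on $\lambda_0$. Take three sets of size $n/3$. Make the first a clique, join it completely to the second, and join it to the third by a regular bipartite graph of density $1/2$. Put a perfect matching on the second set. All degrees lie in $[n/6,5n/6]$, and every realization induces a perfect matching on the second set. An independent-edge graph with asymptotically correct marginals has isolated vertices within that set, with high probability.

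### 1.3 The general theorem

Let $E\subseteq\binom{[n]}2$ be any host graph, and let $\mathbf e_v$ be the unit vectors of $\mathbb R^n$. We treat two settings together.

* **Graphs:** $b_{uv}=\mathbf e_u+\mathbf e_v$, $\ \mathcal U=\{\pm\mathbf e_v:v\in[n]\}$ and $\mathcal S=\mathbb R^n$.
* **Orientations:** each edge has a reference direction $u\to v$. Here $b_{uv}=\mathbf e_u-\mathbf e_v$, $\ \mathcal U=\{\mathbf e_v:v\in[n]\}$ and $\mathcal S=\mathbf 1^\perp$.

For $G\in\{0,1\}^E$ put $\deg G=\sum_eG_eb_e$. In the second setting, $G$ records which edges follow their reference direction, and $\deg G$ encodes the out-degrees. If all reference directions go from one side of a bipartition to the other, $\deg G$ encodes the degrees of the bipartite graph $G$.

We say that $\pm\mathbf e_v$ lies *over* $v$. A *lift* of $e$ is a pair $(x,y)\in\mathcal U^2$ with $x-y=b_e$. Each point over an end of $e$ belongs to exactly one lift of $e$. Define symmetric matrices on $\mathbb R^{\mathcal U}$ by
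$$f^{\mathsf T}\mathcal L_ef=\sum_{\text{lifts }(x,y)\text{ of }e}(f(x)-f(y))^2,\qquad \mathcal L(p)=\sum_ec_e\mathcal L_e .$$
The *gap* $\lambda(p)$ is the least eigenvalue of $\mathcal L(p)$ on $\mathbf 1^\perp$.

Let $Q=\sum_ec_eb_eb_e^{\mathsf T}$, and let $L$ be the ordinary Laplacian with weights $c_e$. For orientations, $\lambda(p)=\lambda_2(L)$. For graphs, splitting $f$ into even and odd parts gives $\lambda(p)=\min\{\lambda_2(L),\lambda_{\min}(Q)\}$.

Fix $d$. Call $p\in[0,1]^E$ *fitted* if $\sum_ep_eb_e=d$. Write $\nu_p=\mu_p(\,\cdot\mid\deg G=d)$.

**Theorem 4.** *For each $\alpha\ge1$ there is $C$ with the following property. Let $p$ be fitted, with $\mu_p(\deg G=d)>0$ and $\lambda=\lambda(p)\ge C\log n$. Put $\varepsilon=C\sqrt{\log n/\lambda}$. Then $G^-\sim\mu_{p^-}$, $G\sim\nu_p$ and $G^+\sim\mu_{p^+}$ can be coupled so that $G^-\subseteq G\subseteq G^+$ with probability at least $1-n^{-\alpha}$.*

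**Theorem 5.** *There is an absolute constant $C$ such that, under the same hypotheses, every edge with $0<p_e<1$ satisfies*
$$|\operatorname{logit}\nu_p(G_e=1)-\operatorname{logit}p_e|\le C\log n/\lambda.\tag{2}$$
*Any prescribed values on $k\le\lambda/C$ such edges have probabilities under $\nu_p$ and $\mu_p$ that agree up to a factor $\exp(O(k(k+\log n)/\lambda))$.*

For example, Theorem 4 applies to the following models.

* Biregular subgraphs of $K_{n_1,n_2}$ of density $p$, whenever $p(1-p)\min(n_1,n_2)\gg\log(n_1+n_2)$. The two-sided result of [13] requires polynomially large degrees.
* Uniform $d$-factors of any $r$-regular host that has one, provided its nontrivial eigenvalues are at most $(1-\eta)r$ in absolute value and $\eta d(1-d/r)\gg\log n$.
* Uniform Eulerian orientations of any Eulerian graph with algebraic connectivity $\gg\log n$.

### 1.4 Method

Sequential couplings driven by conditional edge probabilities come from [5, 7, 12]. Switchings go back to McKay [15], and long alternating paths are used in [2, 8]. We add two ideas.

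First, give an alternating step along $e$ the rate $|G_e-p_e|$. The likelihood equation says exactly that the resulting walk is Eulerian for *every* $G$ with degrees $d$. Switching along this walk therefore needs no pseudorandomness of $G$.

Second, we reveal non-edges gradually and refit the model after each step. The refits have mean zero to first order. This process is a localization scheme in the sense of Chen and Eldan [4], close to their negative-fields localization.

## 2. Preliminaries

Constants in $O(\cdot)$ are absolute, and those in $O_\alpha(\cdot)$ depend only on $\alpha$. We use three elementary facts.

**(F1)** For $z\in\mathcal S$ we have $z^{\mathsf T}Qz\ge\lambda\|z\|^2$. Also $\lambda\le2D_v\le n/2$ for every $v$. To see this, test $\mathcal L(p)$ on $f(x)=z\cdot x$ and on the centred indicator of a point.

**(F2)** We have $0\preceq\mathcal L_e\preceq2I$. Changing one coordinate of $p$ changes $\mathcal L(p)$ and $Q$ by at most $1/2$ in norm.

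**(F3)** Define the *tilt* $p^z$ by $\operatorname{logit}p^z_e=\operatorname{logit}p_e+\delta_e$, where $\delta_e=b_e\cdot z$. Coordinates equal to $0$ or $1$ stay fixed. Since $\mu_{p^z}(G)\propto\mu_p(G)\exp(z\cdot\deg G)$, we have $\nu_{p^z}=\nu_p$. Tilting multiplies $c_e$ by a factor between $\exp(-|\delta_e|)$ and $\exp|\delta_e|$. Consequently
$$|p_e^z-p_e-c_e\delta_e|\le c_e\delta_e^2\qquad\text{if }|\delta_e|\le1 .$$

We also use Freedman's inequality in Tropp's matrix form [18]. Let $(Y_j)$ be a martingale of symmetric $N\times N$ matrices. Suppose its increments have norm at most $R$, and $\|\sum_j\mathbb E[(\Delta Y_j)^2\mid\text{past}]\|\le V$ almost surely. Then
$$\mathbb P\big(\max_j\|Y_j-Y_0\|\ge y\big)\le2N\exp\Big(-\frac{y^2}{2V+2Ry/3}\Big).\tag{3}$$

## 3. Switching along an Eulerian walk

**Lemma 6.** *Let $p\in[0,1]^E$ have gap $\lambda\ge C\log n$, with $C$ a large absolute constant. Put $\bar d=\sum_ep_eb_e$ and $Z(k)=\mu_p(\deg G=k)$. Let $x,y\in\mathcal U$, and suppose $k$ and $k'=k+y-x$ are both within $\ell_\infty$-distance $1$ of $\bar d$. Then*
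$$Z(k')\ge(1-O(\log n/\lambda))\,Z(k).$$

**Proof.** Put $N=|\mathcal U|$, $\tau=8\log N/\lambda$ and $T=3\tau$. We may assume $T\le1/10$.

Fix $G$ with $\deg G\in\{k,k'\}$, and define a continuous-time walk on $\mathcal U$. Each lift $(a,a')$ of an edge $e$ gives

* an arc $a\to a'$ of rate $1-p_e$, if $G_e=1$;
* an arc $a'\to a$ of rate $p_e$, if $G_e=0$.

The graph $G$ stays fixed while the walk runs. Let $w(\cdot,\cdot)$ denote the rates, and let $r(a)$ and $r^*(a)$ be the total rates out of and into $a$. For $a$ over $v$,
$$r(a)-r^*(a)=a\cdot(\deg G-\bar d)\in[-1,1],\qquad r(a)+r^*(a)=s_v:=\sum_{e\ni v}|G_e-p_e|.$$
As $|G_e-p_e|\ge c_e$, we have $s_v\ge D_v\ge\lambda/2$. Hence $r(a)$ and $r^*(a)$ lie in $[s_v/3,\,2s_v/3]$.

*Step 1: mixing.* Let $P_t^G$ be the transition kernel. Fix $a_0$, put $f_t=P^G_t(\cdot,a_0)$, and let $g_t$ be $f_t$ minus its average. We have
$$\frac{d}{dt}\sum_af_t(a)=\sum_a(r^*(a)-r(a))f_t(a),$$
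so $\sum_af_t(a)\in[\mathrm e^{-t},\mathrm e^t]$. Also
$$\frac d{dt}\|g_t\|^2=-\sum_{a,a'}w(a,a')(g_t(a)-g_t(a'))^2+\sum_a(r^*(a)-r(a))g_t(a)^2\le-(\lambda-1)\|g_t\|^2 .$$
Thus $\|g_t\|\le N^{-2}$ for $t\ge\tau$. Since $1/N\le1/\lambda\le T$, we obtain
$$NP^G_t(a,a_0)=1+O(T)\quad\text{and}\quad NP_t^G(a,a_0)\le2\qquad(\tau\le t\le T).\tag{4}$$

*Step 2: self-intersections of a free walk.* For a path $\omega$, let $\ell_\omega(v)$ be the time spent over $v$. Let $n_\omega(v)$ be the number of jumps along edges containing $v$. Put
$$J(\omega,\omega')=\sum_v\ell_\omega(v)\,n_{\omega'}(v),\qquad J(\omega)=J(\omega,\omega).$$
Call $\omega$ a *trail* if it uses no edge of $E$ twice.

Run the walk, or the walk with all arcs reversed, from any point for time at most $T$. From any state, the rate of jumping to a point over a given vertex $v$ is at most $1$. So after any stopping time, the expected number of further arrivals over $v$ is at most $T$. In particular, $\mathbb E\,n_\omega(v)\le1+2T\le2$.

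The number $n_\omega(v)$ is at most twice the number of sojourns over $v$. Hence $J(\omega)\le2\sum|I|$, where the sum is over ordered pairs $(I,I')$ of sojourn intervals over the same vertex. There are three kinds of pair.

* Pairs with $I'=I$ contribute at most $T$.
* Pairs with $I'$ later than $I$ contribute at most $T^2$ in expectation, by the bound on further arrivals.
* Pairs with $I'$ earlier than $I$ contribute at most $2T^2$ in expectation. Indeed, while over $v$ the walk departs at rate at most $2s_v/3$. After each departure, the expected further time over $v$ is at most $3T/s_v$.

Thus $\mathbb EJ(\omega)=O(T)$. The rate of reusing an edge is at most the number of previously used edges at the current vertex. So $\mathbb P(\omega\text{ is not a trail})\le\mathbb EJ(\omega)=O(T)$.

For two independent such walks we have $\mathbb EJ(\omega,\omega')\le2T$. Conditioning on $\omega'$ shows in the same way that they share an edge with probability at most $2T$.

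*Step 3: fixing the endpoint.* We claim that
$$\mathbb E_x\big[(J(\omega)+\mathbf 1\{\omega\text{ is not a trail}\})\,\mathbf 1\{\omega_T=y\}\big]=O(T/N).\tag{5}$$
With respect to counting measure on state sequences and Lebesgue measure on jump times, a path has density
$$\varphi_G(\omega)=\prod_{\text{jumps}}|G_e-p_e|\cdot\exp\Big(-\int r(\omega_t)\,dt\Big).$$
Since $|r-r^*|\le1$, this is at most $\mathrm e^T$ times the density of its time reversal under the reversed-arc walk.

Cut $\omega$ into three pieces $\omega^1,\omega^2,\omega^3$ of duration $\tau$, and consider the measure $N\,\mathbb P_x(\,\cdot\cap\{\omega_T=y\})$. By (4), integrating out any one piece gives a factor $NP^G_\tau\le2$. So, up to a factor $2\mathrm e^T$:

* the marginal of $\omega^1\omega^2$ is dominated by a free walk from $x$;
* that of $\omega^2\omega^3$, read backwards, is dominated by a free reversed-arc walk from $y$;
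* that of $(\omega^1,\omega^3)$ is dominated by two independent walks of these two kinds.

Now
$$J(\omega)\le J(\omega^1\omega^2)+J(\omega^2\omega^3)+J(\omega^1,\omega^3)+J(\omega^3,\omega^1),$$
and any repetition of an edge occurs within one of the three pairs of pieces. These quantities are invariant under time reversal, so Step 2 proves (5).

*Step 4: switching.* Let $\deg G=k$, and let $\omega$ be a trail from $x$ to $y$ of duration $T$. Obtain $G'$ by flipping $G_e$ on every edge of $\omega$. Flipping the edge of an arc $a\to a'$ adds $a'-a$ to the degree vector, so $\deg G'=k'$. The time reversal $\bar\omega$ is a trail for $G'$ from $y$ to $x$. The map $(G,\omega)\mapsto(G',\bar\omega)$ is injective and preserves the reference measure. Moreover,
$$\mu_p(G)\prod_{e\in\omega}|G_e-p_e|=\mu_p(G')\prod_{e\in\omega}|G'_e-p_e|,$$
because each flipped edge contributes $c_e$ to both sides.

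Over $v$, the out-rates for $G$ and $G'$ differ by at most $n_\omega(v)$. Therefore
$$\mu_p(G)\,\varphi_G(\omega)\,\mathrm e^{-J(\omega)}\le\mu_p(G')\,\varphi_{G'}(\bar\omega).$$
Sum over $G$ and integrate over trails. By (4), (5) and $\mathrm e^{-J}\ge1-J$, the left side gives at least $Z(k)(1-O(T))/N$. By (4), the right side gives at most $Z(k')(1+O(T))/N$. ∎

**Proof of (2).** Replace $p_e$ by $0$, and let $Z$ refer to the new model. Its mean degree vector is $d-p_eb_e$, and its gap is at least $\lambda-1/2$. Lemma 6, applied in both directions, gives $Z(d-b_e)=(1+O(\log n/\lambda))Z(d)$. Finally,
$$\frac{\nu_p(G_e=1)}{\nu_p(G_e=0)}=\frac{p_e\,Z(d-b_e)}{(1-p_e)\,Z(d)}.\qquad∎$$

## 4. Probing and refitting

In this section $q\in[0,1]^E$ is fitted and has gap $\Lambda\ge C\log n$, with $C$ a large absolute constant. The quantities $c_e,D_v,Q,L$ refer to $q$. Let $Q^{-1}$ be the inverse on $\mathcal S$, and for $f,g\in E$ put
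$$K_{fg}=b_f^{\mathsf T}Q^{-1}b_g,\qquad R_g=K_{gg}.$$
Then
$$R_g\le2/\Lambda,\qquad\sum_fc_fK_{fg}^2=R_g,\qquad (b_g\cdot z)^2\le R_g\,z^{\mathsf T}Qz\quad(z\in\mathcal S).\tag{6}$$

**Lemma 7.** *For every $g\in E$, we have $\sum_fc_fR_f|K_{fg}|=O(\log n/\Lambda)$.*

**Proof.** Let $z\in\mathcal S$. Average the inequality $|z_u|\le|b_{uv}\cdot z|+|z_v|$ over $v$ with weights $c_{uv}/D_u$. By Cauchy–Schwarz and (F1),
$$|z_u|\le D_u^{-1/2}\big((z^{\mathsf T}Qz)^{1/2}+\|z\|\big)\le2D_u^{-1/2}(z^{\mathsf T}Qz)^{1/2}.$$
Taking $z=Q^{-1}b_{uv}$ gives $R_{uv}\le8(1/D_u+1/D_v)$.

Next, $Q^{-1}b_g=\int_0^\infty \mathrm e^{-tQ}b_g\,dt$. We have $|\mathrm e^{-tQ}|\le \mathrm e^{-tL}$ entrywise. This follows by expanding the exponentials of $t(nI-Q)$ and $t(nI-L)$, since $|nI-Q|=nI-L$ entrywise.

Put $T=\log n/\Lambda$ and $\phi=\int_0^T\mathrm e^{-tL}|b_g|\,dt$. The part of the integral for $Q^{-1}b_g$ beyond $T$ has norm at most $\sqrt2/(n\Lambda)$. So for $f=uv$,
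$$|K_{fg}|\le\phi_u+\phi_v+3/(n\Lambda).$$
The matrix $\mathrm e^{-tL}$ is doubly stochastic. Hence $\|\phi\|_1=2T$, and $L\phi=|b_g|-\mathrm e^{-TL}|b_g|$ has $\ell_1$-norm at most $4$. Using $D_u\ge\Lambda/2$, we conclude that
$$\sum_fc_fR_f|K_{fg}|\le8\sum_u\sum_v\frac{c_{uv}}{D_u}\Big(\phi_u+\phi_v+\frac3{n\Lambda}\Big)=8\sum_u\Big(2\phi_u-\frac{(L\phi)_u}{D_u}\Big)+\frac{24}\Lambda=O(T).\qquad∎$$

**Lemma 8.** *Let $q^*\in[0,1]^E$ be obtained by adding $\xi$ to the coordinate $q_e$. Then there is $z\in\mathcal S$ such that $(q^*)^z$ is fitted and $z^{\mathsf T}Qz\le144\,\xi^2R_e$. In particular, $\|z\|=O(1/\Lambda)$ and $|b_e\cdot z|\le12|\xi|R_e$.*

**Proof.** On $\mathcal S$ consider
$$F(z)=\sum_f\log\big(1-q_f^*+q_f^*\exp(b_f\cdot z)\big)-d\cdot z .$$
Its gradient is $\sum_f(q^*)^z_fb_f-d$. Thus $F(0)=0$ and $\nabla F(0)=\xi b_e$. On the ball $\|z\|\le1/2$, (F1)–(F3) show that the Hessian is at least $\mathrm e^{-1}(Q-I/2)\succeq Q/6$. So on this ball
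$$F(z)\ge z^{\mathsf T}Qz/12-|\xi|\,(R_e\,z^{\mathsf T}Qz)^{1/2}.$$
The right side is positive whenever $z^{\mathsf T}Qz>144\xi^2R_e$, and in particular on the boundary of the ball. The minimizer over the ball is therefore an interior critical point satisfying the stated bound. The last two assertions follow from (F1) and (6). ∎

**End of the proof of Theorem 5.** Condition on the $k$ prescribed values one at a time, refitting by Lemma 8 after each. By induction, after $j\le\lambda/C$ steps the total tilt has norm $O(j/\lambda)$, and the gap is at least $\exp(-O(j/\lambda))(\lambda-j/2)\ge\lambda/2$. By (2), the next conditional probability agrees with its value under $\mu_p$ up to a factor $\exp(O((j+\log n)/\lambda))$. Multiply these estimates. ∎

### One step of the process

Assume now that $\nu_q$ is defined and that all $q_e<1$. Call $e$ *alive* if $q_e>0$, and *dead* otherwise. Put $\pi_e=\nu_q(G_e=1)$. By (2),
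$$|\pi_e-q_e|=O(c_e\log n/\Lambda),\qquad\pi_e\le2q_e,\qquad1-\pi_e\le2(1-q_e).\tag{7}$$
Fix $h\in(0,1/2]$, and put
$$\theta=\frac h{|E|},\qquad q'_e=q_e+h(1-q_e),\qquad\kappa_e=\frac{h(1-\pi_e)}{q_e'}.$$
Note that
$$1-\kappa_e=\frac{(1-h)q_e+h\pi_e}{q'_e}.\tag{8}$$

A *step* chooses $e\in E$ uniformly. If $e$ is dead, nothing happens. Otherwise we *probe* it: with probability $\kappa_e$ we replace $q_e$ by $0$, and otherwise by $q_e'$. Call the result $q^*$, and put $\xi=q_e^*-q_e$. We then replace $q^*$ by the fitted vector $(q^*)^z$ of Lemma 8. Write $\delta_g=b_g\cdot z$.

A probe is a Bayesian update. To see this, sample $G\sim\nu_q$, and if $G_e=0$, announce this fact with probability $h/q_e'$. An announcement has probability $\kappa_e$. Silence multiplies the odds parameter $q_e/(1-q_e)$ by $(1-h/q'_e)^{-1}$, which turns it into $q_e'/(1-q_e')$. In both cases the posterior is $\nu_{q^*}=\nu_{(q^*)^z}$. Hence *the measure $\nu_q$ is a martingale under steps*.

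**Lemma 9.** *For every $g\in E$, one step satisfies*
$$|\delta_g|=O(1/\Lambda),\qquad\mathbb E\,\delta_g^2=O(\theta/\Lambda),\qquad|\mathbb E\,\delta_g|=O(\theta\log n/\Lambda).$$

**Proof.** The first bound follows from Lemma 8. By (8), $\mathbb E[\xi\mid e]=h(\pi_e-q_e)$. Both $\pi$ and $q$ are fitted, so
$$\mathbb E[\xi b_e]=\theta\sum_f(\pi_f-q_f)b_f=0.\tag{9}$$
By (7) and (8),
$$\mathbb E[\xi^2\mid e]=\kappa_eq_e^2+(1-\kappa_e)h^2(1-q_e)^2\le\frac{2hc_e\,(q_e+h(1-q_e))}{q'_e}=2hc_e.\tag{10}$$

Write $(q^*)^z_f-q^*_f=c_f\delta_f+\rho_f$. By (F3), $|\rho_f|\le c_f\delta_f^2$ for $f\ne e$. Passing from $q_e$ to $q_e^*$ changes $c_e$ by at most $|\xi|$, so
$$|\rho_e|\le c_e\delta_e^2+2|\xi\delta_e|\le c_e\delta_e^2+24\xi^2R_e.$$
The fitting equation reads $\xi b_e+Qz+\sum_f\rho_fb_f=0$. Multiplying by $b_g^{\mathsf T}Q^{-1}$ gives
$$|\delta_g+\xi K_{eg}|\le24\xi^2R_e|K_{eg}|+\sum_fc_f\delta_f^2|K_{fg}|.\tag{11}$$

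We have $\sum_fc_f\delta_f^2=z^{\mathsf T}Qz=O(1/\Lambda)$. By Cauchy–Schwarz, the square of the last sum in (11) is therefore $O(1/\Lambda)\sum_fc_fK_{fg}^2\delta_f^2$. Put $\Gamma=\max_f\mathbb E\,\delta_f^2$. Then (6), (10) and (11) give
$$\mathbb E\,\delta_g^2=O\big(R_g(\theta+\Gamma/\Lambda)\big).$$
Taking the maximum over $g$ and using $R_g\le2/\Lambda$ gives $\Gamma=O(\theta/\Lambda)$. Substituting back gives the sharper bound $\mathbb E\,\delta_g^2=O(\theta R_g)$.

Finally, $\mathbb E[\xi K_{eg}]=0$ by (9). Taking expectations in (11) now yields
$$|\mathbb E\,\delta_g|=O(\theta)\sum_fc_fR_f|K_{fg}|,$$
and Lemma 7 completes the proof. ∎

## 5. Proof of Theorem 4

Edges with $p_e\in\{0,1\}$ are deterministic. Remove them and adjust $d$. Put
$$\gamma=\sqrt{\log n/\lambda},\qquad h=1/\lambda,\qquad\theta=h/|E|.$$
By choosing $C$ large, we may assume that $\gamma$ is small in terms of $\alpha$.

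Start from $q=p$ and perform steps. The *time* after $j$ steps is $t=j\theta$. We stop as soon as $t\ge\log(1/\gamma)$, or earlier if the state ceases to be good in the sense defined next.

### 5.1 Good states

For an alive edge $g$, let $S_g$ be the product of the survival probabilities $1-\kappa_g$ over all its probes so far. Define
$$A_g=\frac1{1-p_g}\log\frac{q_gS_g}{p_g},\qquad B_g=t+\log\frac{1-q_g}{1-p_g},\qquad W_g=\frac{p_g(1-p_g)}{S_g}.$$
For dead edges put $W_g=0$. On $\mathbf 1^\perp\subset\mathbb R^{\mathcal U}$ define
$$H_g=\mathcal L(p)^{-1/2}\mathcal L_g\,\mathcal L(p)^{-1/2},\qquad Y=\sum_gW_gH_g.$$
Then $0\preceq H_g\preceq(2/\lambda)I$. Initially $A_g=B_g=0$ and $Y=I$.

The state is *good* if $\|Y-I\|\le1/2$ and $|A_g|,|B_g|\le1$ for all alive $g$. For alive $g$ we have the identity
$$q_g(1-q_g)=W_g\exp\big((1-p_g)A_g+B_g-t\big).$$
So in a good state, for all alive $g$,
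$$\Lambda:=\lambda(q)\ge\lambda\mathrm e^{-t}/15,\qquad1-q_g\le3\mathrm e^{-t}(1-p_g),\qquad W_g\le3q_g.\tag{12}$$
Before stopping, $\Lambda\ge\gamma\lambda/15=\log n/(15\gamma)$. Thus Section 4 applies at every step.

### 5.2 The process stays good

Consider one step from a good state. All expectations below are conditional on the past.

*The scalar processes.* Let $g$ be alive, and let $\iota$ be the indicator that $g$ is probed, so that $\mathbb E\,\iota=\theta/h$. If $g$ survives, then $1-q_g^*=(1-h\iota)(1-q_g)$. By (8), a survived probe multiplies $q_gS_g$ by $1+h(\pi_g-q_g)/q_g$.

The tilt changes $\log q_g^*$ by $(1-q_g^*)(\delta_g+O(\delta_g^2))$. It changes $\log(1-q_g^*)$ by $-q_g^*\delta_g+O(\delta_g^2)$. Using (7) and $|\delta_g|=O(1/\Lambda)$, we get
$$\Delta A_g=\frac{1-q_g}{1-p_g}\Big(\delta_g+O(\delta_g^2)+O\Big(\frac{\iota h\log n}\Lambda\Big)\Big),$$
$$\Delta B_g=-q_g\delta_g+(\theta-h\iota)+O(\delta_g^2)+O\big(\iota h(h+1/\Lambda)\big).$$
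On the step in which $g$ dies, *define* its increments by these formulas with the $O(\cdot)$ terms omitted. Keep $A_g$ and $B_g$ constant afterwards.

Put $u=\mathrm e^t/\lambda$. Then $1/\Lambda\le15u$, $\ \theta\le h\le u$ and $u\log n\le\gamma\le1$. By Lemma 9 and (12), each of $X=\Delta B_g$ and $X=\mathrm e^t\Delta A_g$ satisfies
$$|X|=O(u),\qquad\mathbb EX^2=O(\theta u),\qquad|\mathbb EX|=O(\theta u\log n).$$

*The matrix process.* A probe of $e$ replaces $W_e$ by $0$ with probability $\kappa_e$, and by $W_e/(1-\kappa_e)$ otherwise. No other $W_g$ changes. Hence $Y$ is a martingale.

By (8), $1-\kappa_e\ge q_e/(2q_e')$. With (12), this shows that the new value of $W_e$ is at most $6$, so $\|\Delta Y\|=O(1/\lambda)$. Given that $e$ is probed, the variance of the new value is
$$W_e^2\,\frac{\kappa_e}{1-\kappa_e}\le3q_eW_e\cdot\frac{4h(1-q_e)}{q_e}\le36h\,\mathrm e^{-t}W_e.$$
Since $H_e^2\preceq(2/\lambda)H_e$, it follows that
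$$\mathbb E(\Delta Y)^2\preceq\frac{72\theta\mathrm e^{-t}}{\lambda}\,Y\preceq\frac{108\theta\mathrm e^{-t}}{\lambda}\,I.$$

*Summation.* Over all steps,
$$\sum\theta\mathrm e^t=O(1/\gamma),\qquad\sum\theta\mathrm e^{-t}=O(1),\qquad\sum\theta=O(\log(1/\gamma)).$$
Since $1/\lambda=\gamma^2/\log n$, the stopped processes obey these deterministic bounds:

| Process | Largest increment | Total conditional variance | Total absolute drift |
|---|---|---|---|
| $A_g$ | $O(\gamma^2/\log n)$ | $O(\gamma^2/\log n)$ | $O(\gamma^2\log(1/\gamma))$ |
| $B_g$ | $O(\gamma/\log n)$ | $O(\gamma/\log n)$ | $O(\gamma)$ |
| $Y$ | $O(\gamma^2/\log n)$ | $O(\gamma^2/\log n)$ | $0$ |

Apply (3) to the martingale parts, and take a union bound over these at most $n^2$ processes. With probability at least $1-n^{-\alpha}/2$, at all times up to and including the stopping time,
$$|A_g|=O_\alpha(\gamma),\qquad|B_g|=O_\alpha(\sqrt\gamma),\qquad\|Y-I\|=O_\alpha(\gamma).\tag{13}$$

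As $\gamma$ is small, on this event the final state is good, and so $t\ge\log(1/\gamma)$. By (12), every edge alive at the end satisfies $1-q_g\le3\gamma(1-p_g)$. Hence, for some $C_1=C_1(\alpha)$,
$$\log(S_g/p_g)=(1-p_g)A_g-\log q_g\le C_1\gamma(1-p_g).$$
Take $\varepsilon=2C_1\gamma\le1$. Then
$$\log(p_g^+/p_g)=-\log\big(1-(1-p_g)(1-\mathrm e^{-\varepsilon})\big)\ge(1-p_g)\varepsilon/2.$$
Therefore, on the event (13),
$$S_g\le p_g^+\quad\text{for every edge }g\text{ alive at the end}.\tag{14}$$
This remains true for any larger $\varepsilon$.

### 5.3 The coupling

Let $(U_e)_{e\in E}$ be independent and uniform on $[0,1]$, and independent of the choices of edges to probe. Run the process by killing a probed alive edge $e$ exactly when $U_e>S_e(1-\kappa_e)$, where $S_e$ is the value before the probe.

Given the history of probes and outcomes, the variables $U_e$ of the alive edges are independent and uniform on $[0,S_e]$. So this construction has the required transition probabilities.

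At the stopping time, sample $G\sim\nu_q$ using fresh randomness. Since $\nu_q$ is a martingale and the stopping time is bounded, $G$ has law $\nu_p$. Put $G^+=\{e:U_e\le p_e^+\}$, which has law $\mu_{p^+}$.

Every edge $e$ of $G$ is alive, so $U_e\le S_e$. By (14),
$$\mathbb P(G\subseteq G^+)\ge1-n^{-\alpha}/2.$$

For the lower inclusion, apply this result to $1-p$, which has the same gap and is fitted to $\sum_eb_e-d$. Taking complements couples $G^-\sim\mu_{p^-}$ with $G\sim\nu_p$ so that $\mathbb P(G^-\subseteq G)\ge1-n^{-\alpha}/2$. Finally, sample $G^-$ and $G^+$ conditionally independently given $G$. ∎

## 6. The uniform model

**Proof of Theorem 1.** Here $E=\binom{[n]}2$ and $\nu_p=\mathcal G(d)$. By Theorems 4 and 5, it suffices to prove $\lambda_2(L)\ge\lambda_0/5$.

Put $y_u=\exp(-|\beta_u|)$. Let $\sigma_u=1$ if $\beta_u\ge0$, and $\sigma_u=-1$ otherwise. We have
$$\tfrac14\exp(-|\beta_u+\beta_v|)\le c_{uv}\le\exp(-|\beta_u+\beta_v|).$$
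So $c_{uv}\ge y_uy_v/4$ for all pairs, and $c_{uv}\le y_uy_v$ when $\sigma_u=\sigma_v$.

Given $f\perp\mathbf 1$, subtract a constant to obtain $g$ with $\sum_uy_ug_u=0$. Put $z_u=\sigma_ug_u$, so that $\|z\|\ge\|f\|$. Since $\sum_{u<v}y_uy_vg_ug_v=-\frac12\sum_uy_u^2g_u^2\le0$,
$$\sum_{u<v}y_uy_v(g_u+g_v)^2\le\sum_{u<v}y_uy_v(g_u-g_v)^2\le4f^{\mathsf T}Lf.$$
This bounds the contribution of equal-sign pairs to $z^{\mathsf T}Qz$. Opposite-sign pairs contribute at most $f^{\mathsf T}Lf$. Hence $\lambda_0\|f\|^2\le z^{\mathsf T}Qz\le5f^{\mathsf T}Lf$. ∎

**Proof of Proposition 2.** Part (c) follows from $\sum_{u<v}(z_u+z_v)^2\ge(n-2)\|z\|^2$.

For (a) and (b), order the degrees decreasingly and first assume that (1) has a solution. Since $d_u-d_v=\sum_{w\ne u,v}(p_{uw}-p_{vw})$, the $\beta_v$ are ordered in the same way.

(a) Put $x_v=\exp\beta_v$ and $H=\{1,\dots,2d_{\max}+1\}$. Let $X=\sum_{u\notin H}x_u$ and $X'=\sum_{v\in H}x_v$.

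For $u\notin H$ we have $2d_{\max}\,p_{1u}\le d_1$, so $p_{1u}\le1/2$. Thus $x_ux_v\le1$ for every $v$, and consequently $p_{uv}\ge x_ux_v/2$ and $c_{uv}\ge x_ux_v/4$ for $v\neq u$. Also $p_{uv}\le x_ux_v$ for all pairs.

Counting expected edges outside $H$, and between $H$ and its complement, gives
$$X^2\ge M-2\sum_{v\in H}d_v\ge M/2,\qquad XX'/2\le M/4.$$
Hence $X'\le X$. It follows that $d_v\le2x_vX$ for all $v$, and that $x_u\le X'/3\le X/3$ for $u\notin H$.

Given $z$, put $\zeta=\sum_{u\notin H}x_uz_u$ and $\zeta'=\sum_{v\in H}x_vz_v$. Then
$$\begin{aligned}4z^{\mathsf T}Qz&\ge\sum_{\substack{u<v\\u,v\notin H}}x_ux_v(z_u+z_v)^2+\frac12\sum_{u\notin H,\;v\in H}x_ux_v(z_u+z_v)^2\\&\ge\sum_{u\notin H}x_u(X-2x_u)z_u^2+\zeta^2+\zeta\zeta'+\frac X2\sum_{v\in H}x_vz_v^2.\end{aligned}$$
Now $\zeta^2+\zeta\zeta'\ge-\zeta'^2/4\ge-\frac X4\sum_{v\in H}x_vz_v^2$. So
$$4z^{\mathsf T}Qz\ge\frac X4\sum_vx_vz_v^2\ge\frac18\sum_vd_vz_v^2,$$
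which gives $\lambda_0\ge d_{\min}/32$.

(b) Put $\rho=\exp(\beta_1-\beta_n)$. For $v\ne1,n$ we have $p_{1v}\ge d_v/(n-1)\ge p_{nv}$. Therefore
$$d_1-d_n=(1-\rho^{-1})\sum_{v\ne1,n}p_{1v}(1-p_{nv})\ge\tfrac23(1-\rho^{-1})\,s.\tag{15}$$
So $\rho\le4$. Every log-odds in row $v$ is then within $\log4$ of $\operatorname{logit}(d_v/(n-1))$, whence $c_{uv}\ge s/(4(n-1))$. As in (c), this gives $\lambda_0\ge s/6$.

It remains to prove existence. Let $d(t)$, $0\le t\le1$, be the segment from the constant vector with entries $M/n$ to $d$. Equation (1) is solvable at $t=0$. The arguments above apply to each real vector $d(t)$, with the original values of $d_{\max}$, $d_{\min}$ and $s$ as bounds. So the solution of $\dot\beta=Q^{-1}\dot d$ has bounded speed and extends to $t=1$. ∎

**Proof of Corollary 3.** (i) By (15), $\log\rho=O((d_{\max}-d_{\min})/s)$. The average of the $p_{uv}$ is $M/(n(n-1))$, and all log-odds lie within $2\log\rho$ of its logit. Apply Theorem 1 and the monotone coupling of product measures.

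(ii) Proposition 2(a) applies for large $n$. Under the same hypothesis, Gao and Ohapkin ([9]; see [10, Proposition 1.3]) proved that, uniformly in $u\neq v$,
$$\mathbb P(uv\in\mathcal G(d))=(1+o(1))\frac{d_ud_v}{M+d_ud_v}.$$
By Theorem 1, $p^\pm_{uv}$ is $1+o(1)$ times this probability, again uniformly. ∎

**Optimality.** Let $D=\min_vD_v$. In cases (a), (b) and (c) we have $D\le d_{\min}$, $D\le s$ (by concavity) and $D\le n/4$, respectively. Since $\lambda_0\le D$, it follows that $\lambda_0\asymp D$ in each case. We show that if $D\ge C\log n$, then $\mathbb P(G\subseteq G^+)\ge1-1/n$ forces $\varepsilon=\Omega(\sqrt{\log n/D})$.

We use the classical converse exponential inequality [6]. There are absolute constants $a_0,a_1>0$ such that a sum $X$ of independent Bernoulli variables with variance $V\ge a_1$ satisfies
$$\mathbb P(X\le\mathbb EX-y)\ge a_0\exp(-a_1y^2/V)\qquad(0\le y\le a_0V).$$

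Suppose $\varepsilon\le a\sqrt{\log n/D}$ with $a$ a small absolute constant, and choose $v$ with $D_v=D$. The degree of $v$ in $G^+$ has mean at most $d_v+2\varepsilon D$ and variance at least $D/2$. Taking $y=2\varepsilon D+1$ shows that this degree is less than $d_v$ with probability $\Omega(n^{-O(a^2)})$, which exceeds $1/n$. On that event $G\not\subseteq G^+$, whatever the coupling.

We have not determined the best constant in $\varepsilon$, and the hitting-time conjecture of [2] remains open.

## References

1. A. Barvinok and J. A. Hartigan, The number of graphs and a random graph with a given degree sequence, *Random Structures Algorithms* 42 (2013).
2. N. Behague, D. Il'kovič and R. Montgomery, A proof of the Kim–Vu sandwich conjecture, arXiv:2510.20765.
3. S. Chatterjee, P. Diaconis and A. Sly, Random graphs with a given degree sequence, *Ann. Appl. Probab.* 21 (2011).
4. Y. Chen and R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, *FOCS* 2022.
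5. A. Dudek, A. Frieze, A. Ruciński and M. Šileikis, Embedding the Erdős–Rényi hypergraph into the random regular hypergraph and Hamiltonicity, *J. Combin. Theory Ser. B* 122 (2017).
6. W. Feller, Generalization of a probability limit theorem of Cramér, *Trans. Amer. Math. Soc.* 54 (1943).
7. P. Gao, M. Isaev and B. D. McKay, Sandwiching dense random regular graphs between binomial random graphs, *Probab. Theory Related Fields* 184 (2022).
8. P. Gao, M. Isaev and B. D. McKay, Kim–Vu's sandwich conjecture is true for $d\gg\log^4n$, arXiv:2011.09449.
9. P. Gao and Y. Ohapkin, Subgraph probability of random graphs with specified degrees and applications to chromatic number and connectivity, *Random Structures Algorithms* 62 (2023).
10. P. Gao and Y. Ohapkin, Embedding theorems for random graphs with specified degrees, arXiv:2302.09729.
11. M. Isaev and B. D. McKay, Asymptotic enumeration of graph factors by cumulant expansion, arXiv:2508.18731.
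12. J. H. Kim and V. H. Vu, Sandwiching random graphs: universality between random graph models, *Adv. Math.* 188 (2004).
13. T. Klimošová, C. Reiher, A. Ruciński and M. Šileikis, Sandwiching biregular random graphs, arXiv:2010.15751.
14. A. Liebenau and N. Wormald, Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, *J. Eur. Math. Soc.* 26 (2024).
15. B. D. McKay, Subgraphs of random graphs with specified degrees, *Congr. Numer.* 33 (1981).
16. B. Mehrdad, Graphs versus loopless digraphs with a given degree sequence, and convergence of uniformly random graphs at every density, arXiv:2611.02191.
17. P. O. Perry and P. J. Wolfe, Null models for network data, arXiv:1201.5871.
18. J. A. Tropp, Freedman's inequality for matrix martingales, *Electron. Commun. Probab.* 16 (2011).
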